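# Demonstrating the spectral gap of deformed AKLT models on 2D degree-3 lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** The spin-3/2 AKLT model is known to be gapped on the four degree-3 Archimedean lattices. It is the point $a^2=3$ of the Niggemann–Klümper–Zittartz family, which on the honeycomb lattice is conjectured to stay gapped up to a Néel transition at $a^2\approx6.46$. We prove that this family is gapped for $1\le a^2\le 6.44$, and that it is Néel ordered and gapless for $a^2\ge6.56$. We also prove the gap for $1\le a^2\le6.8$ on the square-octagon lattice, for $1\le a^2\le7.25$ on the cross lattice, and for every $a\ge1$ on the star lattice. A local measurement reduces the problem to the mixing of a classical spin model, which we compare with a subcritical random-cluster model. No numerical diagonalization is needed.

## I. Introduction

A spectral gap is what makes a ground state the representative of a phase of matter. For the two-dimensional models of Affleck, Kennedy, Lieb and Tasaki (AKLT) [1], decay of correlations was established early [1,2], but the gap took three decades longer. Pomata and Wei [3] obtained it, with numerical assistance, on the honeycomb, square-octagon, cross and star lattices. Lemm, Sandvik and Wang [4] independently treated the honeycomb lattice. Later work covered further lattices [5,6], gave an approach through boundary states [7], and showed that the honeycomb gap survives sufficiently weak perturbations [8].

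These results concern the isotropic point and a small neighborhood of it, whereas the AKLT phase is believed to be much larger. Niggemann, Klümper and Zittartz [9] studied the states

$$\Psi(a)\propto D^{\otimes N}\Psi_{\rm AKLT},\qquad D={\rm diag}(a/\sqrt3,\,1,\,1,\,a/\sqrt3),$$

with $D$ written in the $S^z$ basis. Using an approximate vertex model and Monte Carlo simulation, they found a Néel transition at $a^2\approx6.46$ on the honeycomb lattice. Darmawan, Brennen and Bartlett [10] gave evidence that the states are universal for quantum computation from $a=1$ up to this transition, and stated the conjecture that the disordered phase is gapped. Huang, Wagner and Wei [11] located the transitions on the other lattices numerically and found none on the star lattice. A gap is known for a different deformation, toward graph states [12]. To our knowledge, none has been proved for the present family beyond a perturbative neighborhood of $a^2=3$.

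Here we prove the gap on nearly the whole part of the phase with $a\ge1$. Let $\mathbb T_L$ be the torus of $L\times L$ unit cells, and set

$$H_L(a)=\sum_e h_e .$$

The term $h_e$ is the orthogonal projector with kernel $(D\otimes D)\ker P_e$, where $P_e$ projects the two ends of $e$ onto total spin 3. The unique ground state is $\Psi(a)$, and $\Delta_L(a)$ denotes the gap above it.

**Theorem 1.** *We have $\liminf_L\Delta_L(a)>0$ on the honeycomb lattice for $1\le a^2\le6.44$, on the square-octagon lattice for $1\le a^2\le6.8$, on the cross lattice for $1\le a^2\le7.25$, and on the star lattice for all $a\ge1$. Within these ranges the bound is uniform on compact sets of $a>1$.*

**Theorem 2.** *On the honeycomb lattice with $a^2\ge6.56$, the ground state has Néel order and $\Delta_L(a)\to0$.*

Both theorems also hold for any other nonnegative bond interaction with the same kernel, since it is bounded above and below by multiples of $h_e$.

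Several ingredients come from earlier work. The measurement is a version of those in [10,13]. Obtaining a quantum gap from a classical Markov chain is in the spirit of [14]. Adding independent edges to a loop configuration is the standard link between Ising loops and random clusters [15], and a comparison of loop $O(n)$ models with the Ising model appears in [16].

## II. Constructing a classical model

Until Sec. III D the lattice is one of the three bipartite ones, with sublattices $\mathcal A$ and $\mathcal A'$. The unit cell is chosen so that translations preserve them. We write $B_n(v)$ for the ball of radius $n$ around $v$. The constants $C,c>0$ may depend on $a$ and the lattice, but not on volumes or boundary values.

We use the following facts about the random-cluster measure $\phi_{y,q}$, $q\ge1$, which gives an edge set $\xi$ the weight $y^{|\xi|}q^{\#\text{components}}$ [17].

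- Given all other edges, the odds that an edge is open are $y$ if its ends are already connected, and $y/q$ otherwise.
- The critical point $y_c(q)$ is nondecreasing in $q$. On the honeycomb lattice it is the positive root of $y^3-3qy-q^2$ [18,19].
- On a vertex-transitive lattice with $y<y_c(q)$, the probability that $v$ is connected to distance $n$ is at most $e^{-cn}$, even with wired boundary conditions on $B_n(v)$ [18].
- The Ising model with $\tanh J=x$ corresponds to $q=2$ and $y=2x/(1-x)$.

We also use Holley's inequality [20]. It says that a strictly positive measure dominates another if its one-variable conditional odds are at least as large whenever the conditioning configurations are ordered.

### A. The measurement

Put

$$p_z=p=\frac{a^2-1}{a^2+3},\qquad p_x=p_y=p_\perp=\frac{1-p}2,\qquad t=\frac p{1-p}=\frac{a^2-1}4 .$$

A classical spin takes the values $s=\pm e_\alpha$ with prior $\pi(s)=p_\alpha/2$. We call $\alpha\in\{x,y,z\}$ its *color*, and call $x$ and $y$ *transverse*. If $a=1$, the color $z$ is omitted.

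Let $|s\rangle$ be the spin-3/2 coherent state along $s$. Then

$$\sum_s\pi(s)|s\rangle\langle s|=\tfrac14\sum_\alpha p_\alpha\big(S_\alpha^2-\tfrac14\big)=\tfrac38(1-p)D^2 .$$

Hence the vectors $\chi_s=[\tfrac38(1-p)]^{-1/2}D^{-1}|s\rangle$ satisfy $\sum_s\pi(s)|\chi_s\rangle\langle\chi_s|=1$. We use $\chi_s$ on $\mathcal A$ and $\chi_{-s}$ on $\mathcal A'$. Taking overlaps with these vectors maps a quantum state $f$ isometrically, site by site, to a function $f(s)$ in $L^2(\pi)$.

In the polynomial representation [2], $f(s)$ is a value of a polynomial that is homogeneous and cubic in the spinor of each site. The condition $h_ef=0$ says that this polynomial is divisible by the determinant $\epsilon_e$ of the two spinors on $e$. Different edges give coprime factors, and three such factors exhaust the degree at a site. So if $h_ef=0$ for every edge meeting a set $V$, then

$$f(s)=F(s_{V^c})\,\Psi_V(s),\qquad \Psi_V=\prod_{e\text{ meeting }V}\epsilon_e .\tag{1}$$

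In particular the ground state on the torus is unique.

Since $|\epsilon_{uv}|^2\propto1+s_u\cdot s_v$, measuring the ground state gives the law

$$\mu(s)\propto\prod_v\pi(s_v)\prod_{uv}(1+s_u\cdot s_v).$$

For a finite set $V$, let $\mu_V^\tau$ be the corresponding law with boundary values $\tau$. We allow $\tau_u=0$, which deletes the site $u$, and we call a site with $\tau_u\ne0$ a *pin*. These laws are well defined because

$$\sum_s\pi(s)\prod_{j=1}^3(1+s\cdot s_j)=1+\sum_\alpha p_\alpha\sum_{j<k}s_j^\alpha s_k^\alpha\ \ge\ 1-\max_\alpha p_\alpha>0 .\tag{2}$$

A *cluster* is a maximal connected set of sites of one color. It is *anchored* if it is adjacent to a pin of that color. The sign of the spin is constant on each cluster. Given the colors, anchored clusters take the signs of their pins, and the other clusters have independent uniform signs.

Without pins, summing over signs gives a coloring the weight

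$$\prod_vp_{c_v}\cdot2^{\rm cyc},\tag{3}$$

where cyc is the number of independent cycles in the clusters.

### B. Clusters are short

**Proposition 1.** *Suppose that*

$$2t<y_c(2).\tag{4}$$

*If $B_n(v)\subset V$, then for any $\tau$ the cluster of $v$ reaches distance $n$ from $v$ with $\mu_V^\tau$-probability at most $Ce^{-cn}$.*

*Proof.* By conditioning on the spins outside $B_{n-1}(v)$, it suffices to show the following: for all $V$ and $\tau$, the site $v$ is anchored with probability at most $Ce^{-cd}$, where $d={\rm dist}(v,V^c)$.

*Transverse colors.* Let $\theta_V(u)$ be the probability that $u$ lies in an anchored transverse cluster. Suppose that $u$ is adjacent to no pin and has at most two neighbors $i,j$ in $V$. Sample the colors on $V-u$. Attaching $u$ with color $\alpha$ multiplies their weight by $p_\alpha m_\alpha$, where

- $m_\alpha=0$ if $i,j$ lie in anchored $\alpha$-clusters of opposite sign;
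- $m_\alpha=2$ if they lie in the same $\alpha$-cluster, or in anchored $\alpha$-clusters of equal sign;
- $m_\alpha=1$ otherwise.

The site $u$ is then anchored only if $i$ or $j$ lies in an anchored $\alpha$-cluster. Let $\kappa$ be the probability that $m_x=0$ or $m_y=0$. Dropping the color $z$ from the normalization and using $p_x=p_y$, we get

$$\theta_V(u)\le\frac{\theta_{V-u}(i)+\theta_{V-u}(j)-2\kappa}{2-\kappa}\le\frac{\theta_{V-u}(i)+\theta_{V-u}(j)}2 .\tag{5}$$

A missing neighbor contributes zero. If $u$ has three neighbors, (2) gives the analogous bound with a constant $C$ in place of $1/2$, and this is needed only at the first step.

Iterating gives $\theta_V(v)\le C\,2^{-d}c_{d-1}$, where $c_n$ counts the $n$-step self-avoiding walks from $v$. Every edge lies on a cycle of length at most 12. So of the $2^{12}$ non-backtracking continuations of a walk by 12 steps, at least one fails to be self-avoiding. Hence $c_n\le C(2-c)^n$ and $\theta_V(v)\le Ce^{-cd}$.

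*The color $z$.* Let $K_\perp$ be the union of the anchored transverse clusters, and let $B=B_{\lfloor d/2\rfloor}(v)$. Except with probability $Ce^{-cd}$, no site of $B$ lies in or next to $K_\perp\cup V^c$. Condition on such a $K_\perp$ and its colors. This removes the transverse pins and merely forbids certain colors at the sites next to $K_\perp\cup V^c$.

Let $S$ be the set of sites of color $z$, and take $u\in B$. We bound the odds of $u\in S$ given the rest of $S$.

Giving $u$ a transverse color multiplies the weight by at least $1-p$ in total, because adding a site cannot lower the cycle count in (3). Giving it the color $z$ multiplies the weight by at most $p\,2^{k(u,S)}$. Here $k(u,S)$ is the number of independent cycles that $u$ closes in $S\cup B^c$ when $B^c$ is contracted to a point. A conflict of signs can only replace this factor by zero.

Since $k(u,S)$ increases with $S$, Holley's inequality shows that $S\cap B$ is dominated by the law

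$$\nu(S)\propto p^{|S|}(1-p)^{|B\setminus S|}\,2^{{\rm cyc}(S\cup B^c)},$$

again with $B^c$ contracted. This is the law of the nonzero sites for spins $s\in\{1,-1,0\}$ with priors $p/2,p/2,1-p$, bond weights $1+s_us_{u'}$, and boundary value $1$. Therefore $\nu(v\leftrightarrow B^c)=\langle s_v\rangle$.

Expand the product of bond weights. Each site of degree two in the expansion contributes $p$, which we share as $\sqrt p$ between its two edges. This is the high-temperature expansion of an Ising model with $\tanh J=p$ inside $B$ and $\tanh J=\sqrt p$ on the boundary edges. The only difference is at $v$, whose weight is $p$ instead of $p^{1/2}$ or $p^{3/2}$. Hence $\langle s_v\rangle\le p^{-1/2}\langle\sigma_v\rangle^+$. By Griffiths' inequality we may freeze the outer layer of $B$ to $+1$, and (4) then gives exponential decay. $\square$

### C. Loops and random clusters

The factor $2^{\rm cyc}$ in (3) counts the even subgraphs of the clusters. Choose one of them uniformly and call it $\omega$. As the degree is three, $\omega$ is a set of vertex-disjoint colored loops. Its law on $V$ is

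$$\lambda_V(\omega)\propto\prod_{\gamma\in\omega}w_{\alpha(\gamma)}^{|\gamma|},\qquad w_\alpha=p_\alpha .$$

Given $\omega$, the sites off the loops have independent colors with probabilities $p_\alpha$.

The next proposition allows general weights $0\le w_\alpha<1$. Define

$$\Phi(r)=\min\Big\{r,\ \max_e\sum_{\gamma\ni e}r^{|\gamma|}\Big\},$$

where the sum is over the cycles of the lattice through the edge $e$.

**Proposition 2.** *Let $x=\max_\alpha w_\alpha$, and suppose that some $q$ satisfies*

$$q\ge1+\sum_\alpha\Phi(w_\alpha/x),\qquad y:=\frac{qx}{1-x}<y_c(q).\tag{6}$$

*For finite $U\subset V$, one can couple $\lambda_U$, $\lambda_V$ and a random set $W\subset U$ so that no loop joins $W$ to its complement, the two samples agree on $W$, and*

$$\Pr(u\notin W)\le Ce^{-c\,{\rm dist}(u,V\setminus U)} .$$

*Proof.* Form $\eta$ from $\omega$ by opening each remaining edge of the volume independently with probability $x$. With $r_\alpha=w_\alpha/x\le1$,

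$$\Pr(\eta)\propto\Big(\frac x{1-x}\Big)^{|\eta|}\hat Z(\eta),\qquad \hat Z(\eta)=\sum_{\omega\subset\eta}\prod_{\gamma\in\omega}r_{\alpha(\gamma)}^{|\gamma|}.$$

Let $e=uu'\notin\eta$. Write $\hat Z(\eta+e)=\hat Z(\eta)+\sum_\alpha\hat Z_\alpha$, where $\hat Z_\alpha$ collects the terms in which $e$ lies on a loop of color $\alpha$. If $u$ and $u'$ are not connected in $\eta$, every $\hat Z_\alpha$ vanishes. In general there are two bounds.

First, deleting the loop through $e$ gives $\hat Z_\alpha\le\hat Z(\eta)\sum_{\gamma\ni e}r_\alpha^{|\gamma|}$.

Second, fix the loops of the other two colors. The $\alpha$-loops then form an even subgraph of what remains. The ratio of their weight with $e$ to their weight without $e$ is either zero or $r_\alpha\langle\sigma_u\sigma_{u'}\rangle$, in an Ising model with $\tanh J=r_\alpha$. Thus $\hat Z_\alpha\le r_\alpha\hat Z(\eta)$.

It follows that the conditional odds of $e\in\eta$ are $y/q$ if its ends are not connected, and at most $y$ if they are. They are therefore bounded by the odds for $\phi_{y,q}$.

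We finish with the usual exploration coupling [20]. Let $\eta$ and $\eta'$ come from $\lambda_U$ and $\lambda_V$, and let $\xi$ have the free law $\phi_{y,q}$ on $V$. Reveal edges one at a time. At each step choose an unrevealed edge that meets the set $\mathcal C$ of sites joined to $V\setminus U$ by revealed open edges of $\xi$. By Holley's inequality for the unrevealed edges, we can keep $\eta,\eta'\le\xi$ throughout.

When no such edge remains, put $W=V\setminus\mathcal C$. Every edge leaving $W$ is closed in both $\eta$ and $\eta'$. The joint weight of loops and edges factorizes across a closed cut. So in both samples the loops in $W$ have law $\lambda_W$, independently of the rest, and we take them equal. Finally, $u\notin W$ requires a path of $\xi$ from $u$ to $V\setminus U$, and $\xi$ is subcritical. $\square$

### D. Loss of boundary information

Pins of opposite sign introduce negative weights into the loop expansion. We avoid these by first removing the clusters that touch pins.

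**Proposition 3.** *Assume (4) and (6). For every finite $V$ and every $\tau$, there is a coupling of $\mu_V^\tau$ and $\mu_V^0$ with*

$$\Pr(s_v\ne s_v')\le Ce^{-c\,{\rm dist}(v,V^c)} .$$

*Proof.* In the sample from $\mu_V^\tau$, let $K$ be the union of all anchored clusters. Let $M$ be the set of sites of $V\setminus K$ adjacent to $K\cup V^c$. Given $K$ and its colors, the colors on $V\setminus K$ have weight (3), except that some colors are forbidden on $M$.

Choose a uniform even subgraph of the clusters in $V\setminus K$. Let $K'$ consist of $K$, $M$ and the loops that meet $M$. Condition on these data and on the colors in $K'$. On $U=V\setminus K'$, the remaining loops have exactly the law $\lambda_U$, and the other sites have independent colors.

Apply Proposition 2, and use the same colors on $W$ in both samples. A cluster that lies in $W$ together with all its neighbors is then a cluster of both samples and is not anchored. Give it the same sign in both.

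Let $n=\lfloor{\rm dist}(v,V^c)/4\rfloor$, which we may assume is large. The spins at $v$ agree unless one of the following occurs.

1. $K'$ meets $B_{2n}(v)$.
2. $K'$ avoids $B_{2n}(v)$, but $B_n(v)\not\subset W$.
3. The cluster of $v$ in the sample from $\mu_V^0$ reaches distance $n$.

In the first case, some site of $B_{3n+1}(v)$ has a cluster reaching distance $n-2$ from it. Indeed, either $M$ or $K$ meets $B_{3n}(v)$, so that an anchored cluster meets $B_{3n+1}(v)$, or a loop runs from $B_{2n}(v)$ to the outside of $B_{3n}(v)$. Propositions 1 and 2 and a union bound now give probability at most $Ce^{-cn}$ for each of the three events. $\square$

## III. Checking the lattices

Table I summarizes the ranges obtained in this section.

| Lattice | Gap proved for | Numerical transition [11] |
|---|---|---|
| Honeycomb | $1\le a^2\le6.44$ | $a^2\approx6.46$ |
| Square-octagon | $1\le a^2\le6.8$ | $a^2\approx7.05$ |
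| Cross | $1\le a^2\le7.25$ | $a^2\approx7.44$ |
| Star | all $a\ge1$ | none found |

*Table I. Proved ranges compared with numerical estimates.*

The critical points $y_c(2)$ are known exactly [21]. They are $1+\sqrt3$ for the honeycomb lattice, more than $3.015$ for the square-octagon lattice, and more than $3.21$ for the cross lattice. In the first three rows of Table I, $2t$ is at most $2.72$, $2.9$ and $3.125$ respectively, so (4) holds.

For $1\le a^2\le5$ we have $x\le1/2$. Since $\Phi(r)\le r$, we may take $q=1+1/x\ge3$, and then $y=(1+x)/(1-x)\le3$. This gives (6) on all three lattices, as $y_c(3)>3$ on the honeycomb lattice too.

It remains to treat $a^2>5$, that is, $t>1$. Here $x=p$, and we take

$$r=\frac{p_\perp}p=\frac1{2t},\qquad q=2+2\Phi(r),\qquad y=qt .$$

### A. The honeycomb lattice

By the cubic equation for $y_c$, condition (6) becomes

$$\Phi(r)<6r^2+4r^3-1 .\tag{7}$$

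For $r\ge0.435$ this follows from $\Phi(r)\le r$.

For smaller $r$ we count cycles. Those of length at most 12 enclose one hexagon, two adjacent hexagons, or three hexagons around a vertex. A given edge lies on 2, 10 and 8 of these, of lengths 6, 10 and 12 respectively. It lies on at most $2^{m-3}$ cycles of length $m$, because the last two steps of a cycle are forced. All lengths are even, so

$$\sum_{\gamma\ni e}r^{|\gamma|}\le\mathcal P(r):=2r^6+10r^{10}+8r^{12}+\frac{(2r)^{14}}{8(1-4r^2)} .\tag{8}$$

The value $a^2=6.44$ corresponds to $r_0=25/68$. There $\mathcal P(r_0)<0.0092$, while the right side of (7) exceeds $0.0097$.

The function $\mathcal P$ is convex and $\mathcal P(0.435)<0.09$. So on $[r_0,0.435]$ it lies below a chord of slope less than 2. The right side of (7) has slope greater than 6 on that interval. Hence (7) holds for all $r\ge r_0$.

### B. The [4.8.8] square-octagon lattice

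A non-backtracking random walk started along $e$ traces a given cycle through $e$ with probability $2^{1-|\gamma|}$. These events are disjoint, so

$$\sum_{\gamma\ni e}2^{-|\gamma|}\le\tfrac12 .\tag{9}$$

An edge lies on at most one square, and all other cycles have length at least 8. Since $2r=1/t<1$, this gives $\Phi(r)\le\frac1{16}t^{-4}+\frac7{16}t^{-8}$, and therefore

$$y\le2t+\tfrac18t^{-3}+\tfrac78t^{-7}.$$

The right side is convex in $t$. It equals 3 at $t=1$ and is less than $3.007$ at $t=1.45$. Thus $y<y_c(2)\le y_c(q)$ up to $a^2=6.8$.

### C. The [4.6.12] cross lattice

An edge lies on at most one square and one hexagon, and all other cycles have length at least 8. Now (9) gives

$$y\le2t+\tfrac18t^{-3}+\tfrac1{32}t^{-5}+\tfrac{27}{32}t^{-7}.$$

This convex function equals 3 at $t=1$ and is less than $3.2$ at $t=25/16$. Thus (6) holds up to $a^2=7.25$.

### D. The [3.12.12] star lattice

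This lattice is not bipartite, but its triangles form the vertices of a honeycomb lattice. We use $\chi_s$ at every site, so the bond weight is $1-s_u\cdot s_v$ and signs alternate along a cluster. Volumes are now unions of triangles, distances are measured between triangles, and $\mathcal A,\mathcal A'$ are the two classes of triangles.

A triangle of a single color has weight zero. Every cluster is therefore a path or an even cycle. Without pins, (3) holds on the colorings that have no single-color triangle.

In an isolated triangle, a given pair of sites has color $\alpha$ with probability

$$b_\alpha=\frac{p_\alpha^2(1-p_\alpha)}{1-\sum_\beta p_\beta^3}<\frac13 .$$

The inequality holds because the three pair events are disjoint and pairs of another color also occur. Attaching a triangle to outer spins $s_1,s_2,s_3$ multiplies the weight, up to a fixed normalization, by

$$1-\sum_\alpha b_\alpha\sum_{j<k}s_j^\alpha s_k^\alpha\ \ge\ 1-3\max_\alpha b_\alpha>0 .\tag{10}$$

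This replaces (2). The left side is at least $2/3$ when one of the $s_j$ is zero.

To recover Proposition 1, let $\theta$ denote the probability of being anchored in any color. Let $u$ lie in a triangle $T$ adjacent to no pin, and suppose that the outer neighbor of $u$ has been deleted. Let $i,j$ be the other two outer neighbors of $T$. For $u$ to be anchored, it must share its color $\alpha$ with another site of $T$ whose outer neighbor is anchored in that color. Each of the two choices has weight $b_\alpha$. Hence

$$\theta_V(u)\le\frac{\tfrac13\,[\theta_{V\setminus T}(i)+\theta_{V\setminus T}(j)]}{2/3}.$$

This is (5) on the honeycomb lattice of triangles, with (10) handling the first step. So Proposition 1 holds for all $a\ge1$, without condition (4).

Expanding $2^{\rm cyc}$ gives disjoint loops on the same honeycomb lattice, with weights $w_\alpha=b_\alpha$. Given the loops, the triangles have independent colorings. Condition (6) holds with $q=4$, because $y<2<y_c(2)$.

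The proof of Proposition 3 now applies with $M$ the set of triangles that contain or adjoin a site of $K\cup V^c$. Thus Proposition 3 holds for every $a\ge1$.

## IV. Completing the bound on the gap

In this section a *node* is a site, or a triangle in the case of the star lattice.

### A. A classical variance bound

Sum out the nodes of $\mathcal A'$, and group the nodes of $\mathcal A$ by unit cell. By (2) and (10), the result is a spin system on $\mathbb Z^2$ with a finite state space and a bounded, finite-range, translation-invariant interaction.

For such systems we use the theorem of Martinelli, Olivieri and Schonmann [22]. Suppose that, for all finite $\Gamma\subset\Lambda$, any two boundary conditions on $\Lambda$ give marginals on $\Gamma$ within total variation distance

$$C\sum_{i\in\Gamma}e^{-c\,{\rm dist}(i,\Lambda^c)} .$$

Then, whenever $\Lambda$ is a square and the boundary conditions differ at one cell $j$, this distance is at most $C'|\Gamma|e^{-c'{\rm dist}(\Gamma,j)}$.

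Proposition 3 supplies the hypothesis. We apply it to the set $V_\Lambda$ formed by the $\mathcal A$-nodes of $\Lambda$ and their neighboring nodes.

Let $Q$ be an $\ell\times\ell$ square, and take $\Gamma$ to be the cells of $Q$ farther from $j$ than a large multiple of $\log\ell$. The theorem shows that the two laws on $Q$ can be coupled so that the expected number of differing cells is at most $C\log^2\ell$.

On a torus with $L$ large, consider the Markov chain that resamples a uniformly chosen translate of $Q$. Start two copies that differ at one cell. There are $\ell^2$ squares that erase the difference, and at most $C\ell$ that can spread it. Fix $\ell$ so large that

$$C\ell\log^2\ell<\ell^2/2 .\tag{11}$$

By path coupling, one step multiplies Lipschitz constants in the Hamming metric by at most $1-\ell^2/(2L^2)$. The same number bounds the eigenvalue of every nonconstant eigenfunction. Therefore every function $\bar g$ of the $\mathcal A$-spins satisfies

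$${\rm Var}\,\bar g\le\frac2{\ell^2}\sum_Q\mathbb E\,{\rm Var}(\bar g\mid s_{\mathcal A\setminus Q}).$$

Now let $g$ depend on all spins, and put $\bar g=\mathbb E[g|s_{\mathcal A}]$. Write $\mathcal E_V(g)=\mathbb E\,{\rm Var}(g|s_{V^c})$.

The function $\mathbb E\big[\mathbb E[g|s_{V_Q^c}]\,\big|\,s_{\mathcal A}\big]$ does not depend on the spins in $Q$. So the term for $Q$ above is at most $\mathcal E_{V_Q}(g)$.

Given $s_{\mathcal A}$, the nodes $b\in\mathcal A'$ are independent. The Efron–Stein inequality then gives $\mathbb E\,{\rm Var}(g|s_{\mathcal A})\le\sum_b\mathcal E_b(g)$. Moreover $\mathcal E_b\le\mathcal E_{V_Q}$ whenever $b\in V_Q$. Together these yield

$${\rm Var}_\mu\,g\le C_\ell\sum_Q\mathcal E_{V_Q}(g).\tag{12}$$

### B. Comparison with the Hamiltonian

For a quantum state $f$, define

$$\mathcal R_V(f)=\min_F\sum_s\pi(s)\,\big|f(s)-F(s_{V^c})\Psi_V(s)\big|^2 ,$$

where $\pi(s)$ is the product prior. The orthogonal projection that realizes this minimum acts only on the spins in $V$ and their neighbors. Since $f\mapsto f(s)$ is a product of on-site isometries, $\mathcal R_V$ is the quadratic form of an operator between 0 and 1 supported on those sites.

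By (1), this operator vanishes on the kernel of $H_V=\sum_{e\text{ meeting }V}h_e$. Hence

$$\mathcal R_{V_Q}(f)\le\gamma_\ell^{-1}\langle f,H_{V_Q}f\rangle,\tag{13}$$

where $\gamma_\ell$ is the least positive eigenvalue of $H_{V_Q}$. It does not depend on $Q$ or $L$.

Normalize $\Psi=\Psi(a)$, and put $g=f/\Psi$ wherever $\Psi(s)\ne0$. Then

$${\rm dist}(f,\mathbb C\Psi)^2={\rm Var}_\mu\,g+\sum_{s:\Psi(s)=0}\pi(s)|f(s)|^2 .$$

The quotient $\Psi/\Psi_V$ is a product of bond factors outside $V$. It follows from the definition of $\mathcal R_V$ that

$$\mathcal E_V(g)+\sum_{s:\Psi_V(s)=0}\pi(s)|f(s)|^2\le\mathcal R_V(f).$$

Every zero of $\Psi$ is a zero of some $\Psi_{V_Q}$, and each edge meets a bounded number of the sets $V_Q$. Combining these facts with (12) and (13) gives

$${\rm dist}(f,\mathbb C\Psi)^2\le C_\ell'\,\gamma_\ell^{-1}\,\langle f,H_Lf\rangle ,$$

with $C'_\ell$ independent of $L$. This is the required gap.

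For fixed $\ell$ and $a>1$, the finitely many optimal coupling costs behind (11) are continuous in $a$. So is $\gamma_\ell$, because the dimension of $\ker H_{V_Q}$ is constant. The bound is therefore locally uniform in $a$, and Theorem 1 follows. $\square$

## V. Closing of the gap on the honeycomb lattice

We now prove Theorem 2. Take $a^2\ge6.56$ and $L\ge8$, so that (8) also holds on the torus. The idea is to bound a percolation model for the $z$-loops from below.

Let $\omega$ denote the set of transverse loops with their colors forgotten. Its bare weight is $\mathcal W(\omega)=\prod_{\gamma\in\omega}2p_\perp^{|\gamma|}$. Let $\mathbb P$ be independent bond percolation with parameter $p$, with configurations $\eta$.

Fix an orientation and a marked edge for every cycle $\gamma$. Let $F_\gamma$ be the event that the marked edge is closed and that no vertex of $\gamma$ has both its forward edge and its edge outside $\gamma$ open.

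On $F_\gamma$, no open cycle meets $\gamma$, and neither does an open path with both ends off $\gamma$. Indeed, $\gamma$ itself is not open. Any other such cycle or path would meet $\gamma$ in arcs, and would use both of the forbidden edges at the rear end of an arc.

Put $F_\omega=\bigcap_{\gamma\in\omega}F_\gamma$ and $\hat{\mathcal W}(\omega)=\mathcal W(\omega)/\mathbb P(F_\omega)$. These events are decreasing, so Harris' inequality gives $\mathbb P(F_\gamma)\ge(1-p)(1-p^2)^{|\gamma|-1}$ and

$$\hat{\mathcal W}(\omega\cup\gamma)\le\rho^{|\gamma|-1}\hat{\mathcal W}(\omega),\qquad\rho=\frac1{2(1+p)} .\tag{14}$$

Define the probability measure

$$\mathbb Q(\eta,\omega)\propto\mathbb P(\eta)\,2^{{\rm cyc}(\eta)}\,\hat{\mathcal W}(\omega)\,1[\eta\in F_\omega].$$

The factor $2^{{\rm cyc}(\eta)}$ counts the even subgraphs of $\eta$. On $F_\omega$ they all avoid $\omega$, and $F_\omega$ depends only on edges meeting $\omega$. Summing over $\eta$ therefore gives each even subgraph $\omega_z$ disjoint from $\omega$ the weight $p^{|\omega_z|}$. So the normalization of $\mathbb Q$ is the partition function of $\mu$.

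Similarly, $2^{{\rm cyc}(\eta)}1[u\leftrightarrow v]$ counts the subgraphs of $\eta$ whose odd vertices are $u$ and $v$. In the bond expansion of $\langle s_u^zs_v^z\rangle$, all terms are nonnegative, and such a subgraph $\omega_z$ has weight at least $p^{|\omega_z|+1}$. Hence

$$\langle s_u^zs_v^z\rangle\ge p\,\mathbb Q(u\leftrightarrow v,\ u,v\notin\omega).\tag{15}$$

For an edge $e$, let $\Sigma$ be the sum of $\rho^{|\gamma|-1}$ over the cycles meeting an end of $e$. Each such cycle uses two of the four edges adjacent to $e$. Since $\rho^2<0.1$, the bound (8) gives

$$\Sigma\le2\mathcal P(\rho)/\rho<0.016 .$$

Two consequences follow from (14). First, given $\eta$, a site lies on $\omega$ with probability at most $\Sigma$. Second, the function $T(\eta)=\sum_\omega\hat{\mathcal W}(\omega)1[\eta\in F_\omega]$ satisfies $T(\eta)\le e^\Sigma T(\eta+e)$, as one sees by deleting the loops that meet $e$.

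Holley's inequality now shows that $\eta$ dominates $\phi_{y,2}$ on the torus, with

$$y=2te^{-0.016}\ge2.78\times0.984>1+\sqrt3=y_c(2).$$

Let $\vartheta>0$ be the density of the infinite cluster for the free measure $\phi_{y,2}$ on the infinite lattice. The FKG inequality and uniqueness of that cluster [17] give $\liminf_L\mathbb Q(u\leftrightarrow v)\ge\vartheta^2$. By (15),

$$\liminf_L\langle s_u^zs_v^z\rangle\ge0.96\,p\,\vartheta^2\qquad\text{for all }u\ne v .$$

Finally, let $O=|\tfrac32\rangle\langle\tfrac32|-|{-\tfrac32}\rangle\langle-\tfrac32|$. Then

$$\sum_s\pi(s)s^z|\chi_s\rangle\langle\chi_s|=(1-a^{-2})\,O .$$

Thus the staggered correlation $\pm\langle O_uO_v\rangle$ obeys the same lower bound at every separation, while $\langle O_u\rangle=0$ by symmetry. This is Néel order. A uniform gap along any sequence of tori would force exponential decay of these correlations [23]. Hence $\Delta_L(a)\to0$. $\square$

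## VI. Note on precision and accuracy

The decimal inequalities in Secs. III and V are evaluations of the displayed elementary functions or of exactly known critical points, rounded in the safe direction. The numerical transition points in Table I serve only for comparison.

The argument gives no numerical value for the gap, since it uses the unspecified constants of [18,22]. At $a^2=3$, the explicit bounds of [3,4] remain the quantitative statements.

## VII. Concluding remarks

We have extended the AKLT gap on all four degree-3 Archimedean lattices from the isotropic point to long intervals of the deformation parameter. On the honeycomb lattice, the gapped interval containing the AKLT point must end between $a^2=6.44$ and $a^2=6.56$. On the star lattice the gap persists for arbitrarily large $a$.

The bounds are tight because, near the transition, the transverse loops are rare. They raise the effective cluster weight from the Ising value $q=2$ to less than $2.02$.

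Two parts of the conjecture stated in [10] remain open. One is the interval between $a^2=6.44$ and the transition itself. The other is $a<1$, where $p$ is negative and the measurement of Sec. II A is unavailable.
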